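\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ka}{\kappa}
\newcommand{\heat}{(\partial_t-\Delta)}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Flows of positively curved hypersurfaces in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine whether positive sectional curvature can replace convexity in the convergence theorems for curvature flows in $\Sp^{n+1}$. If a hypersurface and its polar are moved together, as a wave front, it can: in every dimension $n\ge2$ a self-dual flow exists for all times and, after a parallel translation, converges exponentially fast to a great sphere. The curvature assumption is sharp. As a consequence, the Gau{\ss} map of a closed positively curved hypersurface is an embedding. If the hypersurfaces are required to stay immersed, it cannot: every parabolic curvature flow with an odd speed fails for some positively curved sphere.
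\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study closed hypersurfaces of $\Sp^{n+1}$, $n\ge2$, with positive sectional curvature. By the Gau{\ss} equation their principal curvatures lie in
\[
\mathcal P=\{\ka\in\R^n: 1+\ka_j\ka_k>0\ \text{ for } j\ne k\}.
\]
This class contains the strictly convex hypersurfaces, for which Gerhardt \cite{G} proved the convergence of pairs of dual flows. It also contains those satisfying Huisken's pinching condition \cite{H87}. Its members need be neither convex nor embedded, and the Clifford hypersurfaces $\Sp^k\times\Sp^{n-k}$ lie on its boundary. The question is whether a curvature flow makes all of them round.

To state the answer, combine the hypersurface $x$ and its polar $\nu$, the unit normal, into one map $z=x+i\nu$ with values in $\C^{n+2}$. If only $z$, and not necessarily $x$, is an immersion, we speak of a \emph{front}. A front carries the metric $g=|dz|^2$ and has principal angles $\theta_1\le\dots\le\theta_n$, which are $\theta_j=\arctan\ka_j$ for an immersed hypersurface. It is \emph{positively curved} if
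\begin{equation}\label{pos}
\theta_n-\theta_1<\tfrac\pi2 .
\end{equation}
For an immersed hypersurface this is equivalent to $\ka\in\mathcal P$. The parallel front $e^{is}z$ has the angles $\theta_j+s$. With $\Theta=\sum_j\theta_j$ we consider the flow
\begin{equation}\label{flow}
\dot z=i\,\Theta z+i\,dz(\nabla\Theta).
\end{equation}
Wherever $x$ is an immersion, it moves with normal velocity $-\sum_j\arctan\ka_j$. The polar front solves the same equation up to a parallel translation, so the flow is its own dual.

\begin{thm}\label{main}
Let $M$ be a closed connected manifold of dimension $n\ge2$ and $z_0$ a positively curved front on $M$, for instance an immersed hypersurface with positive sectional curvature. Then \eqref{flow} has a unique smooth solution with initial value $z_0$, which exists and is positively curved for all $t\ge0$. If $m(t)$ denotes the mean value of $\Theta/n$, then
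\[
e^{-im(t)}z(t)\longrightarrow x_\infty+i\nu_\infty
\]
exponentially fast in $C^\infty(M)$. Here $\nu_\infty$ is constant, and $x_\infty$ is a diffeomorphism onto the great sphere orthogonal to $\nu_\infty$.
\end{thm}

The constant in \eqref{pos} is optimal. A Clifford hypersurface has $\theta_n-\theta_1=\frac\pi2$, and the flow only moves it to parallel positions.

\begin{cor}\label{cor}
Let $x_0:M\to\Sp^{n+1}$, $n\ge2$, be a closed connected immersed hypersurface with positive sectional curvature.
\begin{enumerate}
\item[(i)] It is two-sided, and it is regularly homotopic to a diffeomorphism of $M$ onto a great sphere.
\item[(ii)] Distinct points have distinct oriented normal great circles, so the Gau{\ss} map into the Grassmannian of oriented $2$-planes is an embedding. More precisely, $z_0(p)\cdot z_0(q)\ne0$ for $p\ne q$, where the dot is the complex bilinear product.
\end{enumerate}
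Furthermore, the space of positively curved fronts on $\Sp^n$ deformation retracts onto the space of parametrized cooriented great spheres, equivariantly with respect to $O(n+2)$ and $\operatorname{Diff}(\Sp^n)$.
\end{cor}

Part (ii) is a spherical version of Hadamard's theorem. The next result shows that fronts cannot be avoided in Theorem \ref{main}. Call a family of positively curved immersions $x(t)$, $0\le t<t^*$, a \emph{regular solution} of
\begin{equation}\label{Fflow}
\langle\dot x,\nu\rangle=-F(\ka)
\end{equation}
if it is of class $C^2$ in space and $C^1$ in time, and if either $t^*=\infty$ or $x(t)$ shrinks to a point as $t\to t^*$.

\begin{thm}\label{nogo}
Let $n\ge2$, and let $F$ be a symmetric, odd, locally Lipschitz function on $\mathcal P$ whose partial derivatives are locally bounded below by positive constants. Then there is a smooth embedded sphere of revolution in $\Sp^{n+1}$ with positive sectional curvature that is not the initial value of any regular solution of \eqref{Fflow}.
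\end{thm}

Oddness says that the flow does not depend on the choice of the normal.

The problem goes back to Andrews \cite{A}, who asked for the weakest pointwise curvature condition under which surfaces in $\Sp^3$ can be retracted to great spheres. He found that the preservation of positive curvature singles out the speed $\arctan\ka_1+\arctan\ka_2$. He announced, with a sketch of proof, that a Lipschitz modification of this speed in the region $\ka_1\ka_2>1$ deforms every positively curved surface, through such surfaces, to a round point or a great sphere. We know of no complete published proof. By Theorem \ref{nogo} the statement cannot hold for an odd speed and $C^2$ solutions, and Theorem \ref{main} provides a substitute in all dimensions. The convergence theorems for the mean curvature flow in \cite{H87,LX} assume quadratic pinching conditions, which for $n\ge3$ exclude even some convex hypersurfaces. That a closed positively curved hypersurface is diffeomorphic to a sphere also follows from \cite{Mo} and \cite{BW}.

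By a formula of Palmer \cite{P}, the flow \eqref{flow} induces the Lagrangian mean curvature flow of the Gau{\ss} map in the complex quadric $Q_n$. For $n=2$ the Gau{\ss} image is the graph of an area preserving map in $Q_2=\Sp^2\times\Sp^2$, and Theorem \ref{main} is essentially due to M.-T.~Wang \cite{W01,W08}. The condition $1+\ka_j\ka_k>0$ also occurs for Lagrangian graphs in \cite{TW} and, together with a second condition, in \cite{TTW}. Our pinching function is of the kind used in \cite{TTW}, and its use as a weight in the monotonicity formula follows \cite{W01}. In all these papers the submanifold is a graph from the outset. Here the angles are not confined to a fixed interval and no projection is given. The main new step, in Section \ref{null}, shows that \eqref{pos} alone prevents a blow-up limit from having several sheets.

\begin{rem}
Our results do not decide whether the space of positively curved \emph{immersions} retracts onto the great spheres by some other kind of deformation.
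\end{rem}

\section{Definitions and notations}

We write $v\cdot w=\sum v_aw_a$ for complex vectors and call $v$ \emph{null} if $v\cdot v=0$. Lengths and angles refer to the real inner product $\re(v\cdot\bar w)$. Indices denote covariant derivatives or components in a $g$-orthonormal frame, and repeated indices are summed unless an eigenvalue is meant. Let
\[
\mathcal V=\{z=x+i\nu\in\C^{n+2}: z\cdot z=0,\ z\cdot\bar z=2\}
\]
be the manifold of orthonormal pairs $(x,\nu)$. Its quotient $Q_n=\mathcal V/\Sp^1$ is the Grassmannian of oriented $2$-planes. We give it the quotient metric, so that its tangent space at $[z]$ is $E\otimes\C$ with $E=\{x,\nu\}^\perp\subset\R^{n+2}$.

\begin{defn}
A \emph{front} is an immersion $z:M\to\mathcal V$ with $\langle dx,\nu\rangle=0$. Its \emph{Gau{\ss} map} is $[z]:M\to Q_n$.
\end{defn}

The tangent plane $P=dz(T_pM)$ of a front lies in $E\otimes\C$. It is Lagrangian, that is, $P^\perp=iP$, because $d\langle\nu,dx\rangle=0$. Hence
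\[
B_{jk}=z_j\cdot z_k
\]
is a symmetric unitary matrix. Its real and imaginary parts commute, so in a suitable orthonormal frame
\begin{equation}\label{frame}
B_{jk}=e^{2i\theta_j}\delta_{jk},\qquad z_j=e^{i\theta_j}e_j,
\end{equation}
where $(e_j)$ is an orthonormal basis of $E$. The angles are determined modulo $\pi$. A \emph{positively curved front} is a front together with a continuous choice $\theta_1\le\dots\le\theta_n$ of the angles satisfying \eqref{pos}. If $x$ is an immersion, then $\nu_j=\tan\theta_j\,x_j$, and we choose $\theta_j=\arctan\ka_j$. The identity
\[
1+\ka_j\ka_k=\frac{\cos(\theta_j-\theta_k)}{\cos\theta_j\cos\theta_k}
\]
shows that \eqref{pos} then means $\ka\in\mathcal P$. With $\vartheta=\frac12(\theta_1+\theta_n)$, equation \eqref{frame} gives
\begin{equation}\label{sector}
\re\big(e^{-2i\vartheta}\,\xi\cdot\xi\big)\ge\cos(\theta_n-\theta_1)\,|\xi|^2\qquad\forall\,\xi\in P .
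\end{equation}
In particular, a positively curved front has no null tangent vectors except $0$.

\begin{lem}
There is a real, totally symmetric tensor $T$ such that
\begin{align}
z_{jk}&=iT_{jkl}z_l-\tfrac12(\delta_{jk}z+B_{jk}\bar z),\label{gauss}\\
\nabla_lB&=i(T_lB+BT_l),\qquad T_l=(T_{jkl})_{j,k},\label{dB}\\
\Theta_l&=T_{jjl},\qquad T_{jkl;l}=\Theta_{jk}-\tfrac12\im\big((\tr B)\,\bar B_{jk}\big).\label{div}
\end{align}
\end{lem}

\begin{proof}
Expand $z_{jk}$ in the unitary basis $z_l$, $z/\sqrt2$, $\bar z/\sqrt2$. The last two coefficients are found by differentiating $z_j\cdot\bar z=0=z_j\cdot z$. The coefficient of $z_l$ is imaginary, since $z_{jk}$ is orthogonal to $P$, and it is totally symmetric, since $z_k\cdot\bar z_l$ is real. This proves \eqref{gauss}, and \eqref{dB} follows. Taking the derivative of $\det B=e^{2i\Theta}$ gives $\Theta_l=T_{jjl}$.

Since $\bar z_l=\bar B_{lm}z_m$, the imaginary part of the coefficient of $z_m$ in $z_{jk;l}$ is
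\[
T_{jkm;l}-\tfrac12\im(B_{jk}\bar B_{lm}).
\]
By the Ricci identity this is symmetric in $k$ and $l$. Contracting $j$ with $l$ and using $B\bar B=1$ yields the second equation in \eqref{div}.
\end{proof}

Thus the Gau{\ss} map has the second fundamental form $iT_{jkl}z_l$ and the mean curvature vector $i\,dz(\nabla\Theta)$.

We use the following standard facts about the mean curvature flow of a closed submanifold of a compact symmetric space, see \cite{S}. The second fundamental form $A$ satisfies
\begin{equation}\label{A2}
\heat|A|^2\le-2|\nabla A|^2+C|A|^4+C|A|^2 .
\end{equation}
A bound for $|A|$ implies bounds for all its derivatives, and the flow can be continued as long as $|A|$ is bounded. On finite time intervals the area inside a ball of radius $r$ is at most $Cr^n$. This last fact follows from Huisken's monotonicity formula \cite{H90} after an isometric embedding of the ambient space, see \cite{Wh}.

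\section{The self-dual flow}

Differentiating $\langle dx,\nu\rangle=0$ shows that, up to a tangential field, the variations of a front are
\begin{equation}\label{var}
\dot z=ifz+i\,dz(\nabla f),\qquad f=-\langle\dot x,\nu\rangle .
\end{equation}
By \eqref{gauss}, the component of $\dot z_j$ in $E\otimes\C$ is
\[
iS_{jl}z_l-f_lT_{ljk}z_k,\qquad S_{jl}=f\delta_{jl}+f_{jl}.
\]
Hence $\dot g_{jk}=-2f_lT_{ljk}$. In a frame that is kept orthonormal we obtain
\begin{equation}\label{dtB}
\dot B=i(SB+BS),\qquad \dot\Theta=\Delta f+nf .
\end{equation}

By the Legendrian neighbourhood theorem, the fronts near a given one are the $1$-jets of functions on $M$. Up to reparametrization, \eqref{flow} is therefore a scalar equation, and it is strictly parabolic by \eqref{dtB}. So it has a unique smooth solution on a maximal interval $[0,t^*)$, which depends continuously on $z_0$. The Gau{\ss} map moves by mean curvature, and $\dot\Theta=\Delta\Theta+n\Theta$ keeps $\Theta$ bounded on finite intervals. Consequently $t^*<\infty$ is possible only if $|T|$ is unbounded.

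The polar front $z^*=\nu+ix=i\bar z$ has the angles $\frac\pi2-\theta_j$. It satisfies \eqref{var} with $f=\Theta^*-\frac{n\pi}2$, which is the duality mentioned in the introduction.

\begin{lem}\label{evol}
Let $G$ be a smooth symmetric function of the angles, with partial derivatives $G^j$ and $G^{jk}$. As long as the solution of \eqref{flow} is positively curved,
\begin{equation}\label{evolG}
\begin{aligned}
\heat G={}&\sum_jG^j\Big(\Theta+\tfrac12\sum_k\sin2(\theta_k-\theta_j)\Big)
-\sum_{j,k,l}G^{jk}T_{jjl}T_{kkl}\\
&-\sum_l\sum_{j\ne k}(G^j-G^k)\cot(\theta_j-\theta_k)\,T_{jkl}^2 .
\end{aligned}
\end{equation}
At multiple angles the coefficients are extended by continuity.
\end{lem}

\begin{proof}
Both sides are continuous in $B$ when $T$ and $\nabla T$ are fixed, so we may assume that the angles are distinct. By \eqref{dB}, along the geodesic in the direction $l$ the matrix $B$ agrees to second order with $e^{iY}Be^{iY}$, where $Y=sT_l+\frac{s^2}2\nabla_lT_l$. This matrix has the same eigenvalues as $Be^{2iY}$. Second order perturbation theory, together with
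\[
\frac{e^{2i\theta_j}+e^{2i\theta_k}}{e^{2i\theta_j}-e^{2i\theta_k}}=-i\cot(\theta_j-\theta_k),
\]
gives, with no summation over $j$ or $l$,
\[
\theta_j'=T_{jjl},\qquad
\theta_j''=T_{jjl;l}+2\sum_{k\ne j}\cot(\theta_j-\theta_k)T_{jkl}^2 .
\]
On the other hand, \eqref{dtB} and \eqref{div} imply
\[
\dot\theta_j=\Theta+\Theta_{jj}=\Theta+\sum_lT_{jjl;l}+\tfrac12\sum_k\sin2(\theta_k-\theta_j).
\]
The chain rule completes the proof.
\end{proof}

\section{First estimates}

From now on let
\[
G=-\sum_{j<k}\log\cos(\theta_j-\theta_k)\ge0 .
\]
This function depends only on the tangent plane of the Gau{\ss} map, and $\cos(\theta_n-\theta_1)\ge e^{-G}$.

\begin{lem}\label{pinch}
The solution is positively curved on $[0,t^*)$. There is $\delta>0$, depending only on $n$ and $G_0=\max_MG(\cdot,0)$, such that
\begin{equation}\label{Gineq}
\heat G\le-\tfrac23|T|^2-\delta G,\qquad G\le G_0e^{-\delta t}.
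\end{equation}
\end{lem}

\begin{proof}
We have $G^j=\sum_k\tan(\theta_j-\theta_k)$, so $\sum_jG^j=0$. Since the tangent is increasing,
\begin{equation}\label{Gj}
G^j-G^k\ge2\tan(\theta_j-\theta_k)\qquad\text{if }\theta_j\ge\theta_k .
\end{equation}
Moreover,
\[
\sum_{j,k}G^{jk}a_ja_k\ge\sum_{j<k}(a_j-a_k)^2=n\sum_ja_j^2-\Big(\sum_ja_j\Big)^2 .
\]
The two quadratic terms subtracted in \eqref{evolG} therefore add up to at least $2\big(|T|^2-\frac1n|\nabla\Theta|^2\big)$. Every totally symmetric tensor satisfies $\sum_l(\sum_jT_{jjl})^2\le\frac{n+2}3|T|^2$, see \cite[Lemma 2.2]{H84}. So this quantity is at least $\frac{4(n-1)}{3n}|T|^2\ge\frac23|T|^2$.

By \eqref{Gj}, the remaining term is
\[
-\tfrac12\sum_{j<k}(G^j-G^k)\sin2(\theta_j-\theta_k)\le-2\sum_{j<k}\sin^2(\theta_j-\theta_k).
\]
The maximum principle gives $G\le G_0$, so \eqref{pos} is preserved. On the set $\{G\le G_0\}$ the last expression is at most $-\delta G$, and \eqref{Gineq} follows.
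\end{proof}

\section{Submanifolds without null directions}\label{null}

For $c>0$ let $\mathcal K_c$ be the compact set of real $n$-planes $P\subset\C^n$ for which there is a $\vartheta\in\R$ with
\[
\re\big(e^{-2i\vartheta}\xi\cdot\xi\big)\ge c|\xi|^2\qquad\forall\,\xi\in P .
\]
Since $\vartheta$ is unrestricted, a submanifold with tangent planes in $\mathcal K_c$ may spiral. We show that for $n\ge2$ it cannot fold back onto itself. Circles in $\C$ show that this is false for $n=1$.

\begin{thm}\label{fibre}
Let $n\ge2$. There is an orthogonal projection $\pi$ of $\C^n$ onto a real subspace of dimension $n-1$ whose restriction to every $P\in\mathcal K_c$ is surjective, and a constant $C=C(n,c)$, with the following property. Let $z:L\to\C^n$ be a complete connected immersed $n$-manifold with tangent planes in $\mathcal K_c$. Then each fibre of $\pi\circ z$ is diffeomorphic to $\R$, and the image of the arc between two points $p,q$ of a fibre has diameter at most $C|z(p)-z(q)|$.
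\end{thm}

\begin{proof}
We may assume that $L$ is simply connected. Indeed, the conclusion for the universal cover shows that the latter is mapped injectively, so the covering is trivial.

Let $\mathcal I$ be the compact manifold of maximal isotropic subspaces $I\subset\C^n$. They have complex dimension $[n/2]$. Let $\pi_I$ be the orthogonal projection onto $\bar I$. Its kernel is
\[
I^0=\{v: v\cdot w=0\ \ \forall\,w\in I\}.
\]
The bilinear form vanishes on $I^0$ if $n$ is even, and it has rank one on $I^0$ if $n$ is odd. For $P\in\mathcal K_c$, the intersection $P\cap I^0$ therefore has dimension zero in the first case and at most one in the second. In both cases $\pi_I|_P$ is surjective, and by compactness its right inverse of least norm is bounded by some $C(n,c)$.

Since $L$ is complete, paths in $\bar I$ have horizontal lifts to $L$, which are at most $C$ times as long. Thus $\pi_I\circ z$ is a fibre bundle over a vector space. Its fibres are connected and simply connected, because $L$ is.

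\emph{Even $n$.} Now $\pi_I\circ z$ is a bi-Lipschitz diffeomorphism. We take for $\pi$ the composition of $\pi_I$ with the projection onto a real hyperplane of $\bar I$. The fibres are the preimages of straight lines, and the assertion follows.

\emph{Odd $n$.} Now the fibres of $\pi_I\circ z$ are diffeomorphic to $\R$, and $\mathcal I$ is connected. We prove the assertion for every $\pi=\pi_I$. Fix $p\in L$, put $v(q)=z(q)-z(p)$, and let
\[
\mathcal X=\{(I,q)\in\mathcal I\times L:\pi_Iv(q)=0\}.
\]
An orientation of $L$ and the complex orientation of $\bar I$ orient all fibres. Parametrizing the fibres through $p$ by arc length from $p$ identifies $\mathcal X$ with $\mathcal I\times\R$. So there is a locally constant sign $\sigma(I,q)=\pm1$, defined for $(I,q)\in\mathcal X$ with $q\ne p$, which records the side of $p$ on which $q$ lies.

For $v\in\C^n$ let $\mathcal I(v)=\{I:v\in I^0\}$. This set is never empty, and it has two further properties.
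\begin{enumerate}
\item[(a)] If $v$ is null, then $\mathcal I(v)$ is connected. For $v=0$ it is all of $\mathcal I$. Otherwise it consists of the subspaces containing $v$, which correspond to the maximal isotropic subspaces of a nondegenerate space of odd dimension $n-2$.
\item[(b)] If $v$ is not null and $I\in\mathcal I(v)$, then for $v'$ near $v$ the set $\mathcal I(v')$ has an element near $I$. This holds because the orbit of $v$ under $\C^*\cdot SO(n,\C)$ is open.
\end{enumerate}

Let $L_\pm$ be the set of $q\ne p$ such that $\sigma(I,q)=\pm1$ for some $I\in\mathcal I(v(q))$. Both sets are nonempty, they cover $L\setminus\{p\}$, and they are closed in $L\setminus\{p\}$ since $\mathcal I$ is compact. As $L\setminus\{p\}$ is connected, $L_+\cap L_-$ is nonempty. If $q\in L_+\cap L_-$, then $v(q)$ is not null by (a), and so $q$ is an interior point of $L_+\cap L_-$ by (b). We conclude that
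\begin{equation}\label{both}
L_+=L_-=L\setminus\{p\},\qquad v(q)\ne0\quad\forall\,q\ne p .
\end{equation}

Now let $q\ne p$ lie on the fibre of $\pi_I\circ z$ through $p$, say with $\sigma(I,q)=-1$. By \eqref{both} there is $I_0\in\mathcal I(v(q))$ with $\sigma(I_0,q)=1$. Join $I_0$ to $I_1=I$ by a path $I_s$, $0\le s\le1$, whose speed is bounded in terms of $n$. Lift it to a path $(I_s,q_s)$ in $\mathcal X$ with $q_0=q$, letting $q_s$ move orthogonally to the fibres. Differentiating $\pi_{I_s}v(q_s)=0$ gives
\[
|\dot q_s|\le C|v(q_s)| .
\]
By Gronwall's inequality the lift exists for all $s\in[0,1]$, has length at most $C|v(q)|$, and does not meet $p$. Hence $\sigma(I,q_1)=1$.

Finally, move each $q_s$ into the fibre of $\pi_I\circ z$ through $p$ by lifting the straight segment from $\pi_Iv(q_s)$ to $0$. This gives a path from $q$ to $q_1$ inside that fibre, along which $|v|\le C|v(q)|$. Since $q$ and $q_1$ lie on opposite sides of $p$, the path covers the arc from $q$ to $p$.
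\end{proof}

\section{The rescaled flow}

\begin{lem}\label{liou}
Let $L_t\subset\C^n$, $t\le0$, $n\ge2$, be a mean curvature flow of complete connected immersed $n$-manifolds. Assume that the second fundamental form $A$ and all its derivatives are bounded, that $|L_t\cap B_r(y)|\le Cr^n$ for all balls, and that the tangent planes lie in $\mathcal K_c$. Assume also that there is a bounded function $G\ge0$ with bounded derivatives such that $\heat G\le-\frac23|A|^2$. Then $A\equiv0$.
\end{lem}

\begin{proof}
We may assume $0\in L_0$. Let $\rho=(4\pi|t|)^{-n/2}e^{-|z|^2/4|t|}$. The monotonicity formula \cite{H90} with the weight $1+G$ reads
\[
\frac d{dt}\int_{L_t}(1+G)\rho\le-\int_{L_t}\Big(\tfrac23|A|^2+\Big|\vec H+\frac{z^\perp}{2|t|}\Big|^2\Big)\rho .
\]
The integral on the left is bounded, so the right-hand side is integrable over $(-\infty,0)$. Hence there are $t_k\to-\infty$ such that $L^k=|t_k|^{-1/2}L_{t_k}$ satisfies
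\begin{equation}\label{small}
\int_{L^k\cap B_R}\big(|A|^2+|z^\perp|^2\big)\to0\qquad\forall\,R>0 .
\end{equation}

A subsequence of the $L^k$ converges as varifolds to a measure $V$ on $\C^n\times\mathcal K_c$. Let $\phi(z,P)$ be a test function and $e\in\C^n$, and identify each plane with the projection onto it. The divergence theorem for the field $\phi\,e^\top$ and \eqref{small} give
\[
\int D_z\phi(z,P)(Pe)\,dV=0 .
\]
Thus $V$ is invariant under the translations $(z,P)\mapsto(z+Pe,P)$. By \eqref{small} it is supported in $\{z\in P\}$. Consequently $V$ is a superposition of planes through the origin,
\[
V=\int_{\mathcal K_c}\big(\mathcal H^n|_P\otimes\delta_P\big)\,d\mu(P),
\]
and the area bounds imply $\int_{L_{t_k}}\rho\to\mu(\mathcal K_c)$.

We claim that $\mu(\mathcal K_c)\le1$. Let $\pi$ be the projection of Theorem \ref{fibre}. The part of a fibre of $L^k$ lying in $B_1$ is contained in a single arc $\gamma\subset B_C$. The direction of the fibre is a smooth function of the tangent plane, so the total curvature $k_\gamma$ of $\gamma$ is at most $C\int_\gamma|A|$. If $k_\gamma\le1$, the length of $\gamma\cap B_1$ is at most $2/\cos k_\gamma\le2+2k_\gamma$. If $k_\gamma>1$, integrating the derivative of $\langle z,\gamma'\rangle$ shows that the whole length of $\gamma$ is at most $C(2+k_\gamma)\le3Ck_\gamma$. In both cases
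\[
\operatorname{length}(\gamma\cap B_1)\le2+C\int_\gamma|A| .
\]

Let $D_\epsilon$ be the open ball of radius $\epsilon$ in the image of $\pi$, and let $J\le1$ be the Jacobian of $\pi$ on the tangent planes. The coarea formula yields
\[
\int_{L^k\cap B_1\cap\pi^{-1}(D_\epsilon)}J\le2|D_\epsilon|+C\int_{L^k\cap B_C}|A| .
\]
The last term tends to zero by \eqref{small}. For $P\in\mathcal K_c$ and $y\in D_\epsilon$, the line $P\cap\pi^{-1}(y)$ meets $B_1$ in a segment of length at least $2-C\epsilon$. Passing to the limit we obtain $(2-C\epsilon)\mu(\mathcal K_c)\le2$, and the claim follows.

The function $\int_{L_t}\rho$ is nonincreasing, its limit as $t\to0$ is at least one, and its limit as $t\to-\infty$ is at most one. So it is constant, and the flow is self-similar, $L_t=|t|^{1/2}L_{-1}$. Since $|A|$ stays bounded as $t\to0$, we conclude that $A\equiv0$.
\end{proof}

\begin{thm}\label{long}
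The solution of \eqref{flow} exists for all times.
\end{thm}

\begin{proof}
Suppose that $t^*<\infty$. Choose $(p_k,t_k)$ such that
\[
\lambda_k=|T|(p_k,t_k)=\max_{M\times[0,t_k]}|T|\to\infty .
\]
Rescale the flow of the Gau{\ss} maps parabolically by $\lambda_k$ about these points. A subsequence converges smoothly, as pointed immersions, to an ancient mean curvature flow of complete connected submanifolds of a tangent space $E\otimes\C\cong\C^n$ of $Q_n$. The limit satisfies $|A|\le1$, with equality at the base point, and it has bounded area ratios.

By \eqref{sector} and Lemma \ref{pinch}, its tangent planes lie in $\mathcal K_c$ with $c=e^{-G_0}$. The function $G$ and the inequality $\heat G\le-\frac23|T|^2$ are scale invariant and pass to the limit. This contradicts Lemma \ref{liou}.
\end{proof}

\section{Convergence to a sphere}

\begin{lem}\label{decay}
There is $\delta>0$ such that $|\nabla^kT|\le C_ke^{-\delta t}$ for all $k\ge0$.
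\end{lem}

\begin{proof}
Where $G\le1$ we have $|G^j|\le C\sqrt G$, and hence $|\nabla G|^2\le CG|T|^2$. For a constant $K>0$, the inequalities \eqref{A2} and \eqref{Gineq} give
\[
\heat\big(|T|^2e^{KG}\big)\le e^{KG}\Big\{\big(C-\tfrac23K\big)|T|^4+C|T|^2+K^2|T|^2|\nabla G|^2\Big\}.
\]
Fix $K$ with $C-\frac23K\le-2$. Since $G\to0$ uniformly, for large $t$ the right-hand side is at most $e^{KG}(C|T|^2-|T|^4)$. By the maximum principle and Theorem \ref{long}, $|T|$ is bounded on $[0,\infty)$, and so are its derivatives.

Now \eqref{A2} reads $\heat|T|^2\le C|T|^2$. For large $\Lambda$ we deduce from \eqref{Gineq} that
\[
\heat\big(|T|^2+\Lambda G\big)\le-\delta\big(|T|^2+\Lambda G\big).
\]
So $|T|$ decays exponentially. Since $|\dot g|\le C|T|^2$, the metrics are uniformly equivalent. Interpolation with the bounds for the higher derivatives gives the assertion, with a smaller $\delta$.
\end{proof}

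\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{decay} the metrics converge smoothly, and $\Theta-nm$ decays exponentially in $C^\infty(M)$. The volume element has the logarithmic derivative $-|\nabla\Theta|^2$, and $\dot\Theta=\Delta\Theta+n\Theta$. Hence $\dot m=nm+O(e^{-\delta t})$. The front $\tilde z=e^{-im}z$ satisfies
\[
\dot{\tilde z}=i(\Theta-\dot m)\tilde z+i\,d\tilde z(\nabla\Theta),
\]
and all its spatial derivatives are bounded by \eqref{gauss} and \eqref{dB}. Therefore $\tilde z$ converges exponentially fast in $C^\infty(M)$ to a front $x_\infty+i\nu_\infty$.

The angles $\theta_j-m$ of $\tilde z$ tend to zero, because $G\to0$ and $\Theta-nm\to0$. So $d\nu_\infty=0$, and $x_\infty$ is a local isometry into the great sphere orthogonal to $\nu_\infty$. It is a covering, and a diffeomorphism since $n\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) If $x_0$ were one-sided, the connected double cover carrying a unit normal would have an involution $\tau$ with $z_0\circ\tau=\bar z_0$. Conjugation changes the sign of the angles and maps solutions of \eqref{flow} to solutions. So the symmetry would persist, $m$ would vanish, and $\nu_\infty\circ\tau=-\nu_\infty$. This is impossible for a constant unit vector.

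For any function $\psi$, the map $\re(e^{-i\psi}z)$ takes values in $\Sp^{n+1}$. The component in $E$ of its $j$-th derivative is $\cos(\theta_j-\psi)e_j$. Hence it is an immersion if $|\theta_j-\psi|<\frac\pi2$ for all $j$. This holds for $\psi=\Theta/n$ at all times. At $t=0$ it also holds for $\psi=0$, and so for $\psi=s\Theta/n$ with $0\le s\le1$. These immersions join $x_0$ to $x_\infty$.

(ii) Let $Z$ be the set of times at which $z(p)\cdot z(q)=0$ for some $p\ne q$. We have
\[
-2\,z(p)\cdot z(q)=(z(p)-z(q))\cdot(z(p)-z(q)).
\]
By \eqref{sector} and the bounds for the derivatives of $z$, this does not vanish for distinct points in a fixed neighbourhood of the diagonal. So $Z$ is closed. In the limit the product equals $\langle x_\infty(p),x_\infty(q)\rangle-1$, so $Z$ is bounded. It remains to prove that $Z$ is open in $[0,\infty)$, for then $Z$ is empty.

Let $t_0\in Z$, with corresponding points $p$ and $q$, and let $P\subset E\otimes\C$ be the tangent plane at $q$. We first note that
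\begin{equation}\label{onto}
\xi\mapsto b\cdot\xi\ \text{ maps $P$ onto $\C$ for every null vector $b\in E\otimes\C$, $b\ne0$.}
\end{equation}
Otherwise a nonzero complex multiple of $\bar b$ would lie in $P^\perp=iP$, contrary to \eqref{sector}.

Since $z(p)\cdot z(q)=0$, we can write $z(p)=\alpha z(q)+b$ with a null vector $b\in E\otimes\C$. If $b\ne0$, then $q$ is a regular zero of the function $z(p)\cdot z$ by \eqref{onto}, and such a zero persists for $t$ near $t_0$.

If $b=0$, we use the chart
\[
w\mapsto\big[z(q)+w-\tfrac14(w\cdot w)\bar z(q)\big],\qquad w\in E\otimes\C,
\]
of $Q_n$, formed at the time $t_0$. In this chart the product of two points is a nonzero multiple of $(w-w')\cdot(w-w')$. Let $w_t$ be the image of $p$ at time $t$, and $N_t$ the image of a small neighbourhood of $q$. If $w_t\in N_t$, then $t\in Z$. Otherwise translate $w_t$ to the origin and dilate so that $N_t$ has distance one from it. Along a subsequence of any sequence of such times $t\to t_0$, the dilated manifolds converge in $C^1_{\rm loc}$ to an affine plane $P+v$ with $v\notin P$.

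Two real quadratic forms on a space of dimension at least three that have no common nontrivial zero have a positive definite linear combination \cite{C}. The forms $\re(\lambda\,w\cdot w)$, $\lambda\ne0$, have signature $(n,n)$. Hence the $(n+1)$-dimensional space $P+\R v$ contains a nonzero null vector. It does not lie in $P$, so we may take it in $P+v$. By \eqref{onto} it is a regular zero of $w\cdot w$ on $P+v$, and it persists on the approximating manifolds. Thus $t\in Z$ for all $t$ near $t_0$. The Gau{\ss} map is an immersion, and it is injective because $[z(p)]=[z(q)]$ implies $z(p)\cdot z(q)=0$.

Finally, the retraction consists of the parallel translations $e^{-ism(0)}z_0$, $0\le s\le1$, followed by $\tilde z(t)$, $0\le t\le\infty$. It is equivariant and fixes the great spheres with vanishing angles. It is continuous at $t=\infty$, because the constants in Lemmas \ref{pinch} and \ref{decay} are locally uniform in $z_0$.
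\end{proof}

\section{Flows of immersions}

We prove Theorem \ref{nogo}. The idea is to look at the rim of a thin disc. If the speed is bounded there, the rim develops an edge, as in the examples of \cite{AMZ}. If it is unbounded, the rim retreats so quickly that it runs into a bent part of the disc, where it cannot be positively curved.

Write the points of $\Sp^{n+1}$ as
\[
(\sin r\,\omega,\ \cos r\cos\varphi,\ \cos r\sin\varphi),\qquad\omega\in\Sp^{n-1},\quad0\le r\le\tfrac\pi2 .
\]
A sphere of revolution is generated by a curve $(r(s),\varphi(s))$, parametrized by arc length, with both ends on the axis $\{r=0\}$. In the region $r<\frac\pi2$ it has the principal curvature $\ka_{\rm rot}=\cot r\,\langle\nu,Dr\rangle$ with multiplicity $n-1$, and the curvature $\ka_{\rm prof}$ of the generating curve. With $\rho=\sin r$ and $w=\varphi'\cos^2r$ we have
\begin{equation}\label{rot}
\rho^2+\rho'^2+w^2=1,\qquad\rho''=-(1+\ka_{\rm rot}\ka_{\rm prof})\rho .
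\end{equation}

\begin{lem}\label{thin}
Let $0<r_*<\frac\pi2$, and let $\psi$ be a smooth function with $\psi'(r_*)\ne0$. There is $\epsilon_*>0$ such that no positively curved $C^2$ sphere of revolution satisfies both $\max r=r_*$ and $|\varphi-\psi(r)|\le\epsilon_*$.
\end{lem}

\begin{proof}
Consider such a sphere. By \eqref{rot}, $\rho$ is strictly concave. Let it attain its maximum at $s_0$. Then $w(s_0)\ne0$, and after reversing the parameter we may assume $w(s_0)>0$.

If $w(s)\le0$, then $w(s_1)=0$ for some $s_1$ between $s_0$ and $s$. By concavity and \eqref{rot},
\[
\rho'(s)^2\ge\rho'(s_1)^2=1-\rho(s_1)^2\ge\cos^2r_* .
\]
Hence $w(s)^2\le\sin^2r_*-\sin^2r\le2(r_*-r)$. So wherever $\varphi'\le0$ we have
\[
\Big|\frac{d\varphi}{dr}\Big|=\frac{|w|}{|\rho'|\cos r}\le\frac{\sqrt{2(r_*-r)}}{\cos^2r_*}.
\]

For small $\ell>0$, the part of the curve with $r\ge r_*-\ell$ consists of one arc on which $r$ increases and one on which it decreases. On each of them $\varphi$ can decrease by at most $C\ell^{3/2}$, where $C=C(r_*)$. On the other hand, the changes of $\varphi$ along the two arcs are
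\[
\pm\big(\psi(r_*)-\psi(r_*-\ell)\big)
\]
up to an error $2\epsilon_*$, and both signs occur. This is a contradiction if first $\ell$ and then $\epsilon_*$ are chosen small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nogo}]
Assume that every smooth, embedded, positively curved sphere of revolution is the initial value of a regular solution.

The set $\mathcal P$ is convex in the coordinates $\arctan\ka_j$. Hence $F(\ka)\le F(\ka')$ whenever $\ka,\ka'\in\mathcal P$ and $\ka_j\le\ka'_j$ for all $j$. Writing solutions locally in time as normal graphs, we see from the maximum principle that they are unique. So they remain spheres of revolution $M_t$. If $M_t$ shrinks to a point, that point lies on the axis, and $\max_{M_t}r\to0$. Since $F$ is odd, we may use either normal in the comparisons below.

In the central projection $y'=\omega\tan r/\cos\varphi$, $y''=\tan\varphi$ of the hemisphere $\{\cos r\cos\varphi>0\}$, let
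\[
\mathcal E(a,\epsilon)=\{|y'|^2/a^2+y''^2/\epsilon^2=1\}.
\]
This ellipsoid is strictly convex in $\Sp^{n+1}$, and on it $\max r=\arctan a$. We distinguish two cases.

\smallskip
\emph{Case 1: there are $k>0$ and $C_1$ with $F(k,\dots,k,\lambda)\le C_1$ for all $\lambda>0$.}
Let $a=1/k$. For $V>0$ consider the convex sets
\[
U_t=\{|y''|<b(3a-Vt-|y'|)\},\qquad b(s)=\beta(1-e^{-\Lambda s}),
\]
where $\Lambda\ge1$ and $\beta=\Lambda^{-2}$, so that $0<b'\le1$ and $|b''|=\Lambda b'\le1$ for $s\ge0$.

On bounded sets the central projection changes the metric and the second fundamental form only by bounded factors. So at the smooth points of $\partial U_t$ the principal curvatures are nonnegative, and one of them is at least $c|b''|$. As $F(0)=0$, there
\[
F\ge c'|b''|=c'\Lambda b',
\]
while $\partial U_t$ moves inward with speed at most $CVb'$. The constants are independent of $V$ and $\Lambda$. Choose $\Lambda>CV/c'$. Then a solution starting inside $U_0$ cannot touch a smooth point of $\partial U_t$ for a first time. Nor can it touch a singular point, since the tangent cone there contains no hyperplane.

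For small $\epsilon$ we have $M_0=\mathcal E(2a,\epsilon)\subset U_0$, and therefore
\[
\tan\max_{M_t}r\le3a-Vt .
\]
At a maximum point of $r$ with $\tan r\ge a$ we have $\ka_{\rm rot}\le k$, and so $F\le C_1$. Hence the solution exists and satisfies $\tan\max r\ge a$ at least until the time $(\arctan2a-\arctan a)/C_1$. For large $V$ these two statements contradict each other.

\smallskip
\emph{Case 2: $F(k,\dots,k,\lambda)\to\infty$ as $\lambda\to\infty$, for every $k>0$.}
Let $\psi\in C_c^\infty\big((\frac\pi{12},\frac\pi5)\big)$ satisfy $\psi'(\frac\pi6)\ne0$, and let $\Psi$ be the diffeomorphism $\varphi\mapsto\varphi+\psi(r)$. Let $\Sigma$ be the image under $\Psi$ of the great sphere $\{\cos r\sin\varphi=0\}$. We fix $\psi$ so small in $C^2$ that the principal curvatures of $\Sigma$ are less than $\frac12$ in modulus and that $|\langle\nu,Dr\rangle|<\frac1{16}$ on $\Sigma\cap\{0<r<\frac\pi2\}$. Put
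\[
M_0=\Psi\big(\mathcal E(1,\epsilon)\big).
\]
Outside the support of $\psi$ this sphere is strictly convex. Over the support its two sheets converge smoothly to $\Sigma$ as $\epsilon\to0$. So $M_0$ is embedded and positively curved for small $\epsilon$.

Let $\Sigma_t$ be the solution starting from $\Sigma$, and $d$ the signed distance from $\Sigma_t$. There is $t_0>0$, independent of $\epsilon$, such that for $t\le t_0$ the quantities $D^2d$ and $\partial_td$ are bounded in a fixed neighbourhood of $\Sigma$. We may also assume that $|\langle Dd,Dr\rangle|\le\frac18$ in the part of this neighbourhood where $\frac\pi{12}\le r\le\frac\pi3$.

At a maximum point of $|d|$ on $M_t$, compare $M_t$ with the parallel hypersurface of $\Sigma_t$ through that point. The curvatures of the latter differ from those of $\Sigma_t$ by $O(|d|)$. Since $F$ is monotone, odd and locally Lipschitz, $\max|d|$ grows at most exponentially. Thus
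\begin{equation}\label{slab}
|d|\le\eta:=C\epsilon\qquad\text{on }M_t,\quad t\le t_0 .
\end{equation}

Consider the function $u=r+d^2/\eta$, for which $r\le u\le r+\eta$ on $M_t$. Initially $\max u\le\frac\pi4+\eta$. Suppose that $\max r\ge\frac\pi6$ and $\max u\le\frac\pi3$ on $M_t$, and look at a maximum point of $u$. There
\[
Du=Dr+\frac{2d}\eta Dd,\qquad\langle Du,Dr\rangle\ge\tfrac34,\qquad\tfrac34\le|Du|\le3 .
\]
With respect to the normal $\nu=Du/|Du|$ we therefore have
\[
\ka_{\rm rot}\ge k:=\tfrac14\cot\tfrac\pi3 .
\]
The unit tangent $\tau$ of the generating curve satisfies $|\langle\tau,Dd\rangle|=|Dr\wedge Dd|/|Du|\ge\frac14$. Hence, for small $\epsilon$,
\[
\ka_{\rm prof}\ge\frac{D^2u(\tau,\tau)}{|Du|}\ge\frac13\Big(\frac1{8\eta}-C\Big)\ge\frac1{30\eta}.
\]
It follows that, for almost all such $t$,
\[
\frac d{dt}\max_{M_t}u\le-\tfrac34F\Big(k,\dots,k,\frac1{30\eta}\Big)+C,
\]
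and the right-hand side tends to $-\infty$ as $\epsilon\to0$.

The solution cannot end while $\max r\ge\frac\pi6$. So there is a time $t_\epsilon$ at which $\max r=\frac\pi6$, and $t_\epsilon\to0$ as $\epsilon\to0$. Up to this time $M_t$ stays in $\{r\le\frac\pi3\}$, and hence near the part $\{\varphi=\psi(r)\}$ of $\Sigma$. By \eqref{slab} and $\Sigma_{t_\epsilon}\to\Sigma$ we obtain
\[
\sup_{M_{t_\epsilon}}|\varphi-\psi(r)|\to0 .
\]
This contradicts Lemma \ref{thin}.
\end{proof}

\end{document}
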